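\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\vol}{\operatorname{vol}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{propos}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}

\title[Sabitov polynomials in the areas and volumes of faces]{Sabitov polynomials in the areas and volumes of the faces of a polyhedron}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the volume of every simplicial polyhedron in $\R^n$ is a root of a monic polynomial with coefficients depending polynomially on the areas of its $2$-faces, provided that $n$ is even and $n\ge 6$. This fails for all other $n\ge 3$. For every $n\ge 6$, the combinatorial type and the areas leave only finitely many possibilities for the volume. For $1\le k\le n-2$, we also obtain a monic relation whose coefficients depend on the volumes of the faces of dimensions $k$ and~$k+1$. The case $k=1$ is the theorem of Sabitov and Gaifullin that implies the bellows conjecture.
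\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge3$, let $\Delta$ be a simplex with a finite vertex set~$I$, and let $Z=\sum c_\sigma\sigma$ be an $(n-1)$-cycle of~$\Delta$ with integer coefficients. A \textit{simplicial polyhedron of combinatorial type}~$Z$ is a collection of points $p_i\in\R^n$, $i\in I$. Its \textit{facets} are the simplices $\sigma$ with $c_\sigma\ne0$, its \textit{faces} are the faces of these, and its \textit{oriented volume} is
\begin{equation}\label{eq_V}
V_Z=\frac1{n!}\sum_{\sigma=[i_1\ldots i_n]}c_\sigma\det(p_{i_1},\ldots,p_{i_n}).
\end{equation}
The main example is a closed oriented triangulated hypersurface of any topology. Self-intersections and degenerate faces are allowed.

Denote by $S_\tau$ the square of the volume of a face~$\tau$. We regard $V_Z$ and $S_\tau$ as polynomials in the coordinates of the vertices. Let $R_k$ be the $\Q$-algebra generated by the elements $S_\tau$ for all $k$-faces~$\tau$. Then $V_Z$ is integral over~$R_k$ exactly when there is a relation
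\begin{equation}\label{eq_monic}
V_Z^m+a_1V_Z^{m-1}+\cdots+a_m=0,
\end{equation}
valid for all polyhedra of type~$Z$, in which the $a_j$ are polynomials in the squared volumes of the $k$-faces.

Sabitov~\cite{Sab96},~\cite{Sab98} discovered that $V_Z$ is integral over~$R_1$ for $n=3$. Another proof was found by Connelly, Sabitov, and Walz~\cite{CSW97}, and Gaifullin~\cite{Gai11},~\cite{Gai12} extended the theorem to all $n\ge3$. It implies the bellows conjecture: a flexible polyhedron keeps its volume.

In~\cite{Gai13}, with a reference to~\cite{Sab11}, Gaifullin raised the question of whether the areas of $2$-faces can play the role of the edge lengths in this theorem. He settled the case of a simplex, whose volume is integral over~$R_2$ precisely for even $n\ge6$. Our first result answers the question for arbitrary polyhedra.

\begin{theorem}\label{theorem_R}
The volume $V_Z$ is integral over~$R_2$ for every combinatorial type~$Z$ if and only if $n$ is even and $n\ge 6$.
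\end{theorem}

In odd dimensions one has to invert the areas. Let $\Lambda_2$ be the $\Q$-algebra generated by the elements $S_\tau^{\pm1}$ for all $2$-faces~$\tau$.

\begin{theorem}\label{theorem_Lambda}
The volume $V_Z$ is integral over~$\Lambda_2$ for every~$Z$ if and only if $n\ge6$. Moreover, for $n\ge 6$, the polyhedra in~$\R^n$ with a given combinatorial type and given areas of\/ $2$-faces, some of which may be zero, have only finitely many different volumes.
\end{theorem}

These theorems cannot be obtained by first recovering the edge lengths, because the edge lengths are not integral over~$\Lambda_2$. Indeed, apply the map $\operatorname{diag}(t,t^{-1},\ldots,t^{-1})$ to a generic polyhedron. As $t\to\infty$, all areas tend to finite non-zero limits, and all edge lengths tend to infinity.

The next result concerns faces of arbitrary dimension, and has no exceptional values of~$n$. Let $R_{k,k+1}$ be the algebra generated by $R_k$ and~$R_{k+1}$.

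\begin{theorem}\label{theorem_two}
Suppose that $1\le k\le n-2$. Then $V_Z$ is integral over~$R_{k,k+1}$ for every~$Z$.
\end{theorem}

Since $R_{1,2}=R_1$, the case $k=1$ is the Sabitov--Gaifullin theorem, of which we thus get a new proof. The case $k=n-2$ says that the volume is integral over the volumes of the faces of codimensions one and two. One dimension is not enough in general, as Theorem~\ref{theorem_R} shows. However, Theorem~\ref{theorem_two} transfers results for one dimension from simplices to polyhedra: if the volumes of an $l$-simplex and of an $(l+1)$-simplex are integral over the volumes of their $k$-faces, then the same holds for all polyhedra in~$\R^n$, $n\ge l+2$.

A continuous function on an interval that takes finitely many values is constant. So we obtain a bellows theorem in which the faces need not be rigid.

\begin{cor}
The volume of a simplicial polyhedron in~$\R^n$ is constant under any continuous deformation that preserves the volumes of all $k$-faces and $(k+1)$-faces, where $1\le k\le n-2$. If $n\ge6$, it is constant under any continuous deformation that preserves the areas of all $2$-faces.
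\end{cor}

We do not decide whether the last assertion holds for $n=4$ and $n=5$.

Deformations that preserve the volumes of $k$-faces have recently been studied by Cruickshank, Jackson, and Tanigawa~\cite{CJT25} and by Lew, Nevo, Peled, and Raz~\cite{LNPR25}. In particular, by~\cite{CJT25}, a \textit{generic} realisation in~$\R^n$ of a connected simplicial $(n-1)$-manifold has only trivial deformations of this kind if $k\le n-3$. A monic relation~\eqref{eq_monic} constrains \textit{all} realisations, including the flexible ones.

As in~\cite{CSW97},~\cite{Gai12}, and~\cite{Gai13}, we test integrality by valuations. From~\cite{Gai12} we also take the idea of filling the cycle~$Z$ with simplices of bounded volume. There it is carried out by collapsing the complex of all simplices with bounded edges. Our edges are unbounded, and we argue differently. We map the polyhedron to a space of non-Archimedean norms, enlarge the unit balls until the image has dimension less than $n-1$, and obtain the filling from this drop in dimension. The outcome is a condition on the individual facets that bounds the volume (Theorem~\ref{theorem_good}). It yields Theorems~\ref{theorem_Lambda} and~\ref{theorem_two}. In the setting of Theorem~\ref{theorem_R}, the condition may fail for facets whose vertices form two distant clusters. We handle such facets by comparing two different fillings, and it is here that the parity of~$n$ matters.

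Sections~\ref{section_norms} and~\ref{section_top} contain the required facts on norms and a topological lemma. In section~\ref{section_good} we prove the volume bound. Section~\ref{section_areas} describes simplices with bounded areas, and section~\ref{section_two} treats facets with two clusters. The three theorems are deduced in section~\ref{section_final}.

\section{Valuations and norms}\label{section_norms}

All fields have characteristic zero. By a \textit{valuation} of a field~$F$ we mean a non-Archimedean absolute value $|\cdot|\colon F\to\R_{\ge0}$ that is trivial on~$\Q$.

\begin{lem}\label{lem_val}
Let $R\subset F$ be a finitely generated algebra over a subfield of~$F$. If $V\in F$ is not integral over~$R$, then there is a valuation of~$F$ such that $|V|>1$ and $|x|\le1$ for all $x\in R$.
\end{lem}

\begin{proof}
The element $V^{-1}$ is a non-zero non-unit of $R[V^{-1}]$. Hence it lies in a prime ideal of height one of the normalization of this ring. Extend the corresponding discrete valuation to~$F$.
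\end{proof}

Until section~\ref{section_final} we fix a field~$F$ with a valuation, and points $p_i\in F^n$, $i\in I$. The space $F^n$ carries the standard bilinear form $\langle\cdot,\cdot\rangle$, and we put $s_{ij}=\langle p_i-p_j,p_i-p_j\rangle$. Passing to the algebraic closure of the subfield generated by the coordinates of the points, we assume that $F$ is \textit{countable and algebraically closed}. As in~\cite{Gai13}, the symbols $O(\gamma)$ and $o(\gamma)$ stand for elements of~$F$ with $|x|\le\gamma$ and $|x|<\gamma$ respectively.

A \textit{norm} on a finite-dimensional vector space~$E$ over~$F$ is a function of the form $N(\sum x_ae_a)=\max|x_a|\nu_a$, where $\nu_a>0$ are real numbers and $(e_a)$ is a basis, called a \textit{splitting basis} of~$N$. The norms form a metric space with the Goldman--Iwahori distance $\sup_{v\ne0}|\log N(v)-\log N'(v)|$, see~\cite{GoIw63}.

Let $g$ be a symmetric bilinear form on~$E$, and let $N$ be a norm. For any bilinear form~$b$, put $\|b\|=\sup|b(v,w)|/(N(v)N(w))$. This supremum is attained on a splitting basis. Put
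$$
\lambda_j(N)=\inf_{\operatorname{rank}b<j}\|g-b\|,\qquad N^*(v)=\sup_{w\ne0}\frac{|g(v,w)|}{N(w)}.
$$
The numbers $\lambda_1\ge\lambda_2\ge\cdots$ are analogues of singular values. They depend continuously on~$N$.

A \textit{frame} of~$N$ is a splitting basis divided into pairwise orthogonal \textit{blocks} of one or two vectors, subject to the following condition. The \textit{value} of a block $\{e_a,e_b\}$ is $\lambda=|g(e_a,e_b)|/(\nu_a\nu_b)$, where $a=b$ for a block of one vector. If $a\ne b$, we require that $|g(e_a,e_a)|<\lambda\nu_a^2$ and $|g(e_b,e_b)|<\lambda\nu_b^2$. Then $N^*=\lambda N$ on the span of the block, and the Gram determinant of the block has absolute value $\prod\lambda\nu_c^2$, the product being taken over its vectors.

\begin{lem}\label{lem_frame}
Every norm has a frame. In any frame, the values of the blocks, repeated according to their sizes, are $\lambda_1(N),\ldots,\lambda_{\dim E}(N)$.
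\end{lem}

\begin{proof}
We use symmetric Gaussian elimination. Take a splitting basis; we may assume that $\lambda=\|g\|>0$. Choose $a,b$ with $|g(e_a,e_b)|=\lambda\nu_a\nu_b$, taking $a=b$ if possible. This is the first block. The orthogonal projection~$v$ of any other basis vector~$e_c$ to the span of this block satisfies
$$
\lambda N(v)=\max\bigl(|g(e_c,e_a)|/\nu_a,\,|g(e_c,e_b)|/\nu_b\bigr)\le\lambda\nu_c.
$$
So the basis remains splitting when $e_c$ is replaced with $e_c-v$. Now continue in the orthogonal complement of the block. The blocks appear in non-increasing order of their values.

Order any frame in this way, and let $\lambda$ be the value at its $j$th vector. If a bilinear form $b$ has rank less than~$j$, then $b(v,\cdot)=0$ for some $v\ne0$ in the span of the first $j$ vectors. Hence $\|g-b\|\ge N^*(v)/N(v)\ge\lambda$. Equality $\|g-b\|=\lambda$ holds for $b(v,w)=g(v',w)$, where $v'$ is the coordinate projection of~$v$ to the span of the first $j-1$ vectors.
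\end{proof}

For norms on~$F^n$ we always take $g=\langle\cdot,\cdot\rangle$. Expanding vectors $v_1,\ldots,v_n$ in a frame, we obtain
\begin{equation}\label{eq_Had}
|\det(v_1,\ldots,v_n)|^2\le\lambda_1(N)\cdots\lambda_n(N)\,N(v_1)^2\cdots N(v_n)^2.
\end{equation}

To a simplex $\sigma\subset I$ we assign the space $\{x\in F^\sigma\mid\sum x_i=0\}$ with the norm $\max|x_i|$ and the form
\begin{equation}\label{eq_form}
g(x,x')=\Bigl\langle\sum x_ip_i,\sum x'_ip_i\Bigr\rangle=-\frac12\sum_{i,j}s_{ij}x_ix'_j.
\end{equation}
The resulting numbers are denoted by $\lambda_j(\sigma)$. Then $\lambda_1(\sigma)=\max|s_{ij}|$, and the numbers $\lambda_j$ do not increase when we pass to a face. If the \textit{$N$-diameter} $\max_{i,j\in\sigma}N(p_i-p_j)$ is at most~$\kappa$, then, by the definition,
\begin{equation}\label{eq_mono}
\lambda_j(\sigma)\le\kappa^2\lambda_j(N).
\end{equation}

\begin{lem}\label{lem_minors}
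For a $k$-simplex~$\tau$, we have $|S_\tau|=\lambda_1(\tau)\cdots\lambda_k(\tau)$. If $1\le k<\dim\sigma$, and $|S_\tau|\le1$ for all faces $\tau\subset\sigma$ of dimensions $k$ and $k+1$, then
$$
\lambda_1(\sigma)\cdots\lambda_{k-1}(\sigma)\lambda_k(\sigma)^2\le1.
$$
\end{lem}

\begin{proof}
Start the elimination from the basis formed by the edges at one vertex. If the first several blocks contain $j$ vectors in total, then these vectors are obtained from $j$ of the edges by a unitriangular transformation. Hence $\lambda_1\cdots\lambda_j=|S_\tau|$ for a $j$-face~$\tau$. This gives the first assertion. For the second, either $j=k$ occurs, and then $\lambda_k\le1$, or $j=k+1$ occurs and $\lambda_{k+1}=\lambda_k$.
\end{proof}

We need two constructions of norms on~$F^n$. Each produces the largest norm that does not exceed a given function~$h$. If $h$ is changed by a factor between $\kappa^{-1}$ and~$\kappa$, then, by maximality, so is this norm. This proves the continuity assertions in the next two lemmas.

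\begin{lem}\label{lem_gen}
Let finitely many vectors $\xi_a$ span~$F^n$, and let $c_a>0$ be their weights. There is a largest norm~$N$ with $N(\xi_a)\le c_a^{-1}$ for all~$a$. It depends continuously on the weights, and for any matrix $(g'_{ab})$ of rank less than~$j$,
$$
\lambda_j(N)\le\max_{a,b}c_ac_b\,|\langle\xi_a,\xi_b\rangle-g'_{ab}|.
$$
\end{lem}

\begin{proof}
Choose among the $\xi_a$ a basis that maximizes $|\det|\cdot\prod c_a$. Let $N$ be split by this basis, with $\nu_a=c_a^{-1}$. Cramer's rule gives $N(\xi_b)\le c_b^{-1}$ for all~$b$. Maximality and the estimate follow by looking at the chosen basis.
\end{proof}

We say that this norm is \textit{generated} by the weighted vectors. The second construction truncates the passage from a norm to the geometric mean of it and its dual, which is familiar from the theory of buildings of classical groups, cf.~\cite{BrTi87}.

\begin{lem}\label{lem_fill}
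For any norm~$N$ on~$F^n$ and any $\mu>0$, there is a norm $N^{[\mu]}\le N$, depending continuously on $(N,\mu)$, such that $\lambda_j(N^{[\mu]})=\max(\lambda_j(N),\mu)$ for $j=1,\ldots,n$.
\end{lem}

\begin{proof}
Take a frame. In each block, of value~$\lambda$ say, multiply the numbers $\nu_a$ by $\min(1,\sqrt{\lambda/\mu})$. The new norm has the same frame and the required values. It does not exceed the function $\min(N,\sqrt{NN^*/\mu})$, and agrees with it on the frame. So it is the largest norm below this function, and is independent of the frame.
\end{proof}

By the dimension of a compact metric space we mean its covering dimension, see~\cite{Eng78}. We shall estimate it by \textit{counting equations}, as follows. There are countably many bases of~$F^n$. The norms split by a given basis form an isometric copy of~$\R^n$ with the maximum metric, with coordinates $\log\nu_a$. For a fixed division into blocks, the logarithms of the values are non-constant affine functions of disjoint groups of these coordinates. Suppose that every norm in a compact set~$X$ satisfies, in some frame, a system of $c$ independent affine equations taken from a fixed countable list. Then $\dim X\le n-c$ by the countable closed sum theorem. The same argument applies to pairs consisting of a norm and a real parameter.

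\section{A lemma from topology}\label{section_top}

For a point $z\in\Delta$ with barycentric coordinates~$z_i$, we put
$$
y_i(z)=\min(1,\,2z_i\cdot\#I).
$$
The \textit{core} of~$z$ is the non-empty face spanned by the vertices $i$ with $y_i(z)=1$. The core of a point of $\Delta\times\Delta$ is the product of the cores of its two projections. Let $Q$ be either $\Delta$ or $\Delta\times\Delta$, regarded as a cell complex whose cells are the faces.

\begin{lem}\label{lem_top}
Let $Y$ be a cellular $d$-cycle of~$Q$ with support~$K$, where $d\ge1$, and let $X$ be a compact metric space with $\dim X<d$. For each $w\in X\times[0,1]$, let $L(w)$ be a union of pairwise disjoint faces of~$Q$. Assume that
\begin{enumerate}
\item for each face of~$Q$, the set of all $w$ such that this face lies in $L(w)$ is closed,
\item there is a continuous map $f\colon K\times[0,1]\to X$ such that the core of~$z$ lies in $L(f(z,t),t)$ for all $z$ and~$t$.
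\end{enumerate}
Put $L_t=\bigcup_xL(x,t)$ and $L=\bigcup_tL_t$. Then there are cellular chains $C_0$ in~$L_0$, $C_1$ in~$L_1$, and $D$ in~$L$ such that
$$
\partial C_0=\partial C_1=Y,\qquad\partial D=C_1-C_0.
$$
\end{lem}

When the data do not depend on~$t$, we use only the conclusion that $Y$ bounds in~$L$.

\begin{proof}
Put $W=X\times[0,1]$ and $W_i=X\times\{i\}$, $i=0,1$. By~(1), each $w\in W$ has a neighbourhood~$U_w$ such that $L(w')\subset L(w)$ for $w'\in U_w$. By compactness, every sufficiently fine finite open cover $\{O_k\}$ of~$W$ has the following property. For each~$w$, the union of the members containing~$w$ lies in some $U_{w^*}$, where $w^*\in W_i$ if $w\in W_i$. Since $\dim X<d$, we can take such a cover with multiplicity at most~$d$ on $W_0\cup W_1$. Since $\dim W\le d$, we can then shrink its members so that the multiplicity is at most $d+1$ everywhere. Let $\{\psi_k\}$ be a subordinate partition of unity.

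Define $r\colon\Delta\to\Delta$ by taking the barycentric coordinates of~$r(z)$ proportional to $\max(0,\,2z_i\cdot\#I-1)$. On $\Delta\times\Delta$, apply~$r$ to both factors. Then $r$ maps every face to itself, and $r(z)$ lies in the core of~$z$. Note that $K\subset L_0\cap L_1$, because every face is the core of its barycentre.

Choose a vertex in each connected component of each complex $M_k=\bigcup_{w\in O_k}L(w)$. If $w=(f(z,t),t)\in O_k$, let $v_k(z,t)$ be the vertex chosen in the component of~$M_k$ containing~$r(z)$. It is locally constant where it is defined, so the map
$$
h(z,t)=\sum_k\psi_k(w)\,v_k(z,t)
$$
is continuous. The point $r(z)$ and all the vertices $v_k(z,t)$ lie in one component of $L(w^*)$, that is, in one convex face. Therefore the straight-line homotopies from $z$ to~$r(z)$ and from $r(z)$ to $h(z,t)$ stay in~$L$, and stay in~$L_i$ for $t=i$.

The convex hulls of the sets $\{v_k(z,t)\}_k$ form a compact polyhedron $P\subset L$ of dimension at most~$d$. Those with $t=i$ form a polyhedron $P_i\subset P\cap L_i$ of dimension less than~$d$. The cycle $h(Y\times\{i\})$ bounds in~$P_i$. Adding a bounding chain to the track of~$Y$ under the homotopy, we get a class $c_i\in H_{d+1}(L_i,K)$ with boundary~$Y$. The track of $Y\times[0,1]$ shows that the difference $c_1-c_0\in H_{d+1}(L,K)$ is represented by a $(d+1)$-cycle in~$P$. Hence it vanishes. As $\dim K\le d$, cellular representatives of $c_0$ and~$c_1$ are the required chains $C_0$ and~$C_1$.
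\end{proof}

\section{Good simplices}\label{section_good}

We call a simplex $\sigma$ \textit{good} if
\begin{equation}\label{eq_good}
\lambda_1(\sigma)\cdots\lambda_{n-3}(\sigma)\,\lambda_{n-2}(\sigma)^3\le1.
\end{equation}
For $n\ge6$, the left-hand side is at most $(\lambda_1\lambda_4)^3\lambda_4^{n-6}$. Thus,
\begin{equation}\label{eq_14}
\text{if $n\ge6$ and $\lambda_1(\sigma)\lambda_4(\sigma)\le1$, then $\sigma$ is good.}
\end{equation}
For an oriented $n$-simplex we put $\vol[i_0\ldots i_n]=\frac1{n!}\det(p_{i_1}-p_{i_0},\ldots,p_{i_n}-p_{i_0})$, and we extend $\vol$ linearly to $n$-chains. Then $\vol(C)=V_{\partial C}$. In particular, $\vol$ vanishes on boundaries.

\begin{theorem}\label{theorem_good}
If all facets of an $(n-1)$-cycle~$Z$ are good, then $|V_Z|\le1$.
\end{theorem}

\begin{proof}
Let $K$ be the support of~$Z$, and let $0<\delta<1$. For $z\in K$, let $N_z$ be the norm generated by the standard basis of~$F^n$ with weight~$\delta$ and by the vectors $p_i-p_j$ with weights
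$$
\max\bigl(\delta,\,\min(y_i(z),y_j(z))\bigr).
$$
Denote by~$\Gamma$ the largest absolute value of a scalar product of two of these vectors. If $z$ lies in a facet~$\sigma$, then all vectors other than the edges of~$\sigma$ have weight~$\delta$. Take a best approximation of rank less than~$j$ to the form~\eqref{eq_form}, and extend its matrix on the edges of~$\sigma$ by zeros. Lemma~\ref{lem_gen} gives
$$
\lambda_j(N_z)\le\max(\lambda_j(\sigma),\Gamma\delta).
$$
Considering separately the facets with $\lambda_{n-2}(\sigma)>0$ and with $\lambda_{n-2}(\sigma)=0$, we see that for small~$\delta$ the numbers $\lambda_j(N_z)$ satisfy~\eqref{eq_good} for all $z\in K$.

Let $\mu=\mu(z)$ be the unique positive solution of the equation
$$
\mu^3\prod_{j=1}^{n-3}\max(\lambda_j(N_z),\mu)=1.
$$
It is continuous in~$z$, and $\mu\ge\lambda_{n-2}(N_z)$ by~\eqref{eq_good}. Put $f(z)=N_z^{[\mu(z)]}$ and $X=f(K)$. Every $N\in X$ satisfies
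$$
\lambda_1\cdots\lambda_n=1,\qquad\lambda_{n-2}=\lambda_{n-1}=\lambda_n.
$$
A block has at most two vectors, so two different blocks have equal values. This equation is independent of the equation $\lambda_1\cdots\lambda_n=1$. Hence $\dim X\le n-2$.

Let $L(N)$ be the union of the faces of~$\Delta$ of $N$-diameter at most~$1$. By the ultrametric inequality, the maximal ones are pairwise disjoint. The core of~$z$ lies in $L(f(z))$, since $f(z)\le N_z$. By Lemma~\ref{lem_top}, $Z=\partial C$, where each simplex of~$C$ has $N$-diameter at most~$1$ for some $N\in X$. By~\eqref{eq_Had}, the volume of each such simplex is~$O(1)$. So $V_Z=\vol(C)=O(1)$.
\end{proof}

\section{Simplices with bounded areas}\label{section_areas}

We call a simplex~$\sigma$ \textit{admissible} if $|S_\tau|\le1$ for all its $2$-faces~$\tau$, and we put $\alpha(\sigma)=\lambda_1(\sigma)^{1/2}$. In this section $\sigma$ is admissible and $\alpha=\alpha(\sigma)>1$. The two patterns that appear below are the types I and~II of~\cite[Lemma~6.1]{Gai13}. We need the estimates in a different form, so we derive them here.

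Let $\ell_{ij}$ be square roots of~$s_{ij}$, whose signs we shall choose as convenient. Heron's formula reads
\begin{equation}\label{eq_Heron}
-16S_{ijk}=\bigl(s_{ij}-(\ell_{ik}-\ell_{jk})^2\bigr)\bigl(s_{ij}-(\ell_{ik}+\ell_{jk})^2\bigr).
\end{equation}
It shows that the condition $s_{ij}=o(\alpha^2)$ is an equivalence relation on the vertices of~$\sigma$. Its classes will be called \textit{clusters}; there are at least two of them. Suppose that $i,j$ lie in one cluster and $k$ lies in another. One of the factors in~\eqref{eq_Heron} is $o(\alpha^2)$, so $\ell_{ik}=\pm\ell_{jk}+o(\alpha)$. If the signs are chosen so that $\ell_{ik}-\ell_{jk}=o(\alpha)$, then the second factor has absolute value~$\alpha^2$, and hence
\begin{equation}\label{eq_in}
s_{ij}=(\ell_{ik}-\ell_{jk})^2+O(\alpha^{-2}).
\end{equation}

By the \textit{rank} of a symmetric array $(s^0_{ij})_{i,j\in\sigma}$ we mean the rank of the form defined by the right-hand side of~\eqref{eq_form} with $s^0$ in place of~$s$. An array $(x_i-x_j)^2$ has rank at most~$1$. If $\varphi$ maps the vertices of~$\sigma$ to four of them, then the array $s_{\varphi(i)\varphi(j)}$ has rank at most~$3$.

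\begin{lem}\label{lem_many}
\begin{enumerate}
\item If a triangle~$\tau$ lies in one cluster, then $|S_\tau|<1$.
\item If $\sigma$ has exactly three clusters, or has two clusters one of which is a single vertex, then $\lambda_2(\sigma)\le\alpha^{-2}$.
\item If $\sigma$ has at least three clusters, then $\lambda_4(\sigma)\le\alpha^{-2}$.
\end{enumerate}
\end{lem}

\begin{proof}
By~\eqref{eq_in}, the Gram matrix of two edges of~$\tau$ differs by $O(\alpha^{-2})$ from a matrix of rank at most~$1$ with entries $o(\alpha^2)$. This gives~(1). The case of two clusters in~(2) also follows directly from~\eqref{eq_in}.

Suppose that there are at least three clusters. For $i,j,k$ in three different clusters, the product of the four elements $\ell_{ij}\pm\ell_{jk}\pm\ell_{ki}$ is~$O(1)$. The sum or the difference of any two of them has absolute value~$\alpha$. Hence three of them have absolute value~$\alpha$, and the fourth is $O(\alpha^{-3})$.

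We use the following special case of~\cite[Lemma~5.1]{Gai13}. \textit{Let $u_{ab}=u_{ba}$, $a\ne b$, be finitely many non-zero vectors of a vector space over~$\Q$. Assume that for any three different indices one of the vectors $u_{ab}\pm u_{bc}\pm u_{ca}$ is zero. Then either $u_{ab}=\pm(w_a-w_b)$ for some vectors~$w_a$, or there are exactly four indices and, after a change of signs that keeps $u_{ab}=u_{ba}$, all the sums $u_{ab}+u_{bc}+u_{ca}$ are zero.} We take the clusters as indices, and the classes of the $\ell_{ij}$ modulo $o(\alpha)$ as vectors. In both cases we obtain a choice of signs for which
\begin{equation}\label{eq_cocycle}
\ell_{ij}+\ell_{jk}+\ell_{ki}=O(\alpha^{-3})
\end{equation}
whenever $i,j,k$ lie in three different clusters. Here $\ell_{ji}=-\ell_{ij}$ in the first case, and $\ell_{ji}=\ell_{ij}$ in the second.

In the first case $\ell$ is a $1$-cocycle modulo $O(\alpha^{-3})$ on the join of the clusters, viewed as discrete sets. A join of three or more non-empty sets is simply connected. So $\ell_{ij}=x_i-x_j+O(\alpha^{-3})$ for some $x_i\in F$ and all $i,j$ in different clusters. Together with~\eqref{eq_in}, this gives $s_{ij}=(x_i-x_j)^2+O(\alpha^{-2})$ for all $i,j$. Hence $\lambda_2(\sigma)\le\alpha^{-2}$.

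In the second case there are four clusters. Take $i,j,k,l$ in different clusters. Adding~\eqref{eq_cocycle} for $ijk$ and $ijl$, and subtracting it for $ikl$ and $jkl$, we get $\ell_{ij}=\ell_{kl}+O(\alpha^{-3})$. So, modulo $O(\alpha^{-3})$, the element $\ell_{ij}$ depends only on the clusters of $i$ and~$j$. Let $\varphi$ send each cluster to one of its vertices. Using~\eqref{eq_in} again, we get $s_{ij}=s_{\varphi(i)\varphi(j)}+O(\alpha^{-2})$ for all $i,j$. Hence $\lambda_4(\sigma)\le\alpha^{-2}$.
\end{proof}

Now let $\sigma$ have exactly two clusters $A$ and~$B$. Denote by $\beta(\sigma)$ the maximum of $\alpha^{-1}$ and of the numbers $|s_{ij}|^{1/2}$ for $i,j$ in a common cluster. Then $\alpha^{-1}\le\beta(\sigma)<\alpha$.

\begin{lem}\label{lem_twocl}
Put $\beta=\beta(\sigma)$. There is a decomposition $s=s^0+s^1$ into symmetric arrays such that
\begin{enumerate}
\item $s^1_{ij}=O(\alpha^{-2})$ if $i,j$ lie in one cluster, and $s^1_{ij}=O(\alpha^{-1}\beta^{-1})$ otherwise,
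\item $s^0$ has rank at most~$3$, and has rank at most~$1$ on every face~$\tau$ that meets both clusters and satisfies $\beta(\tau)<\beta$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose the roots $\ell_{ab}$, $a\in A$, $b\in B$, congruent to each other modulo $o(\alpha)$. By~\eqref{eq_in}, their differences are $O(\beta)$. We write $\equiv$ for congruence modulo $O(\alpha^{-2}\beta^{-1})$. Replacing the elements $\ell_{ab}$ with congruent ones changes their squares by $O(\alpha^{-1}\beta^{-1})$, and changes the squares of their differences by $O(\alpha^{-2})$. In view of~\eqref{eq_in}, it therefore suffices to establish one of the following two assertions.
\begin{enumerate}
\item[(a)] $\ell_{ab}\equiv x_a-x_b$ for some $x_i\in F$. Then we take $s^0_{ij}=(x_i-x_j)^2$.
\item[(b)] $\ell_{ab}\equiv\ell_{\varphi(a)\varphi(b)}$, where $\varphi$ maps each cluster to two of its vertices, and $|s_{ij}|=\beta^2$ whenever $i,j$ lie in one cluster and $\varphi(i)\ne\varphi(j)$. Then we take $s^0_{ij}=s_{\varphi(i)\varphi(j)}$; a face~$\tau$ as in~(2) is mapped by~$\varphi$ to an edge.
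\end{enumerate}
If $\beta=\alpha^{-1}$, then all $\ell_{ab}$ are congruent, and (a) holds. Assume that $\beta>\alpha^{-1}$.

Call a pair $i,j$ in one cluster \textit{long} if $|s_{ij}|=\beta^2$. For $a,a'\in A$, put $d_b=\ell_{ab}-\ell_{a'b}$. By~\eqref{eq_in}, the pair $a,a'$ is long if and only if $|d_b|=\beta$ for one, and then for every, $b\in B$. In that case \eqref{eq_in} gives $d_{b'}\equiv\pm d_b$. The same holds with $A$ and $B$ interchanged. Consider the expression
$$
m(a,a';b,b')=\ell_{ab}-\ell_{a'b}-\ell_{ab'}+\ell_{a'b'},
$$
which is additive along paths in~$A$ and in~$B$. Call the quadruple \textit{twisted} if $|m|=\beta$. If one of its two pairs is long, then either the quadruple is twisted or $m\equiv0$. If the quadruple is twisted, then both pairs are long, and the minus sign occurs for both. Adding and subtracting the two resulting congruences, we get
\begin{equation}\label{eq_tw}
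\ell_{ab}\equiv\ell_{a'b'},\qquad\ell_{ab'}\equiv\ell_{a'b}.
\end{equation}

Suppose that no quadruple is twisted. One of the clusters, say~$A$, contains a long pair. The relation of not being long is an equivalence relation, so the long pairs form a connected graph on~$A$. By additivity, $m\equiv0$ for all quadruples, which gives~(a).

Suppose that $(a_0,a_1;b_0,b_1)$ is twisted. By additivity, for each $a\in A$, one of the quadruples $(a,a_1;b_0,b_1)$ and $(a_0,a;b_0,b_1)$ is twisted. So \eqref{eq_tw} provides a vertex $\varphi(a)\in\{a_0,a_1\}$ with $\ell_{ab_j}\equiv\ell_{\varphi(a)b_j}$ for $j=0,1$. Similarly, for each $b\in B$ there is $\varphi(b)\in\{b_0,b_1\}$ with $\ell_{a_jb}\equiv\ell_{a_j\varphi(b)}$ for $j=0,1$. A pair in one cluster is then long exactly when $\varphi$ separates it. Given $a$ and~$b$, let $\bar a$ be the element of $\{a_0,a_1\}$ different from~$\varphi(a)$. The pair $a,\bar a$ is long, and the pair $b,\varphi(b)$ is not. Hence $m(a,\bar a;b,\varphi(b))\equiv0$. Since $\ell_{\bar ab}\equiv\ell_{\bar a\varphi(b)}$, we obtain $\ell_{ab}\equiv\ell_{a\varphi(b)}\equiv\ell_{\varphi(a)\varphi(b)}$. This gives~(b).
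\end{proof}

\section{Facets with two clusters}\label{section_two}

In this section $n$ is even, $n\ge6$, and $\alpha>1$ is fixed. An \textit{$\alpha$-cell} is a face $A\times B$ of $\Delta\times\Delta$ such that $\sigma=A\sqcup B$ is an admissible simplex with $\alpha(\sigma)=\alpha$ whose clusters are $A$ and~$B$. It is \textit{thin} if $\lambda_2(\sigma)\le\alpha^{-2}$. Both properties are inherited by the faces of $A\times B$.

Consider the join $J=\Delta*\Delta$. Its vertex set consists of two copies of~$I$, and we attach the point~$p_i$ to both copies of~$i$. So volumes and good simplices make sense in~$J$, and the projection $\pi\colon J\to\Delta$ preserves volumes. A simplex $A*B$ of~$J$ is \textit{pure} if $A$ or $B$ is empty. The correspondence $A\times B\leftrightarrow A*B$ identifies the chain complex of $\Delta\times\Delta$ with the chain complex of~$J$ modulo pure simplices, the dimension being raised by one. In this way we regard chains of $\Delta\times\Delta$ as chains of~$J$ without pure simplices.

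\begin{propos}\label{propos_two}
Let $Y$ be an $(n-2)$-cycle of $\Delta\times\Delta$ consisting of $\alpha$-cells. Then, by adding good pure simplices to~$Y$, one can obtain an $(n-1)$-cycle $\widehat Y$ of~$J$ with $|V_{\widehat Y}|\le1$.
\end{propos}

\begin{proof}
1. \textit{A family of norms.} Let $K$ be the support of~$Y$. Take $\Gamma$ as in the proof of Theorem~\ref{theorem_good}, and $0<\delta<1$ such that $\Gamma\delta\alpha^4\le\alpha^{-2}$. For $z=(z',z'')\in K$, put $y'_i=y_i(z')$ and $y''_i=y_i(z'')$. Let $\sigma$ be the simplex corresponding to the smallest cell containing~$z$, and let $\tau\subset\sigma$ be its face with the clusters $\{i\mid y_i'>\delta\}$ and $\{i\mid y_i''>\delta\}$. Let $\beta=\beta(z)$ be the maximum of $\alpha^{-1}$ and of all the numbers
$$
\min(1,y'_i/\delta,y'_j/\delta)\,|s_{ij}|^{1/2},\qquad
\min(1,y''_i/\delta,y''_j/\delta)\,|s_{ij}|^{1/2}.
$$
This is a continuous function, and $\beta(\tau)\le\beta\le\beta(\sigma)$. Put $\eta=\beta/\alpha$, so that $\alpha^{-2}\le\eta<1$. For $t\in[0,1]$, let $N_{z,t}$ be generated by the standard basis with weight~$\delta$ and by the vectors $p_i-p_j$ with weights
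\begin{equation}\label{eq_weights}
\max\bigl(\delta,\ \min(y'_i,y''_j),\ \eta^{-t}\min(y'_i,y'_j),\ \eta^{t-1}\min(y''_i,y''_j)\bigr).
\end{equation}

We estimate $\lambda_j(N_{z,t})$ by Lemma~\ref{lem_gen}. All weights are at most~$\alpha^2$, and the vectors other than the edges of~$\tau$ have weights at most $\delta\alpha^2$. So the entries involving such vectors contribute at most $\alpha^{-2}\le\beta^{-2}\le\alpha^2$. For two edges of~$\tau$ we have the following bounds. The last column refers to the part of the scalar product that comes from the array~$s^1$ of Lemma~\ref{lem_twocl}, applied to~$\sigma$.
\begin{center}
\smallskip
\begin{tabular}{l|c|c|c}
the two edges&product of weights&scalar product&part from $s^1$\\ \hline
both between the clusters&$\le1$&$O(\alpha^2)$&$O(\alpha^{-1}\beta^{-1})$\\
both in the same cluster&$\le\eta^{-2}$&$O(\beta^2)$&$O(\alpha^{-2})$\\
all other cases&$\le\eta^{-1}$&$O(\alpha\beta)$&$O(\alpha^{-1}\beta^{-1})$
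\end{tabular}
\smallskip
\end{center}
In the last row we have used that $s_{ik}-s_{jk}=O(\alpha\beta)$ for $i,j$ in one cluster of~$\tau$ and $k$ in the other, which follows from~\eqref{eq_in}. Thus, $\lambda_1(N_{z,t})\le\alpha^2$ and $\lambda_4(N_{z,t})\le\beta^{-2}$. If $\beta\ne\beta(\sigma)$, then $\beta(\tau)<\beta(\sigma)$, so even $\lambda_2(N_{z,t})\le\beta^{-2}$. Finally, some edge between the clusters has weight~$1$, so $\lambda_1(N_{z,t})=\alpha^2$.

2. \textit{Two fillings.} Put $f(z,t)=\bigl(N_{z,t}^{[\beta^{-2}]},\beta\bigr)$, and let $X$ be the image of~$f$. Every $(N,\beta)\in X$ satisfies
\begin{equation}\label{eq_X}
\lambda_1(N)=\alpha^2,\qquad\lambda_4(N)=\cdots=\lambda_n(N)=\beta^{-2}.
\end{equation}
Let $T$ be the finite set consisting of $\alpha^{-1}$ and the numbers $\beta(\sigma)$ for the cells of~$K$. Equations~\eqref{eq_X} prescribe the values of at least three blocks. Indeed, for $\beta=\alpha^{-1}$ they prescribe all the values, and otherwise there is a block of value~$\alpha^2$ and there are at least two blocks of value~$\beta^{-2}$. If $\beta\in T$, we have a fourth equation, which fixes~$\beta$. If $\beta\notin T$, then $\lambda_2=\cdots=\lambda_n=\beta^{-2}\ne\lambda_1$, which prescribes the values of at least four blocks. In either case there are four independent equations on the $n+1$ coordinates $\log\nu_a$, $\log\beta$. Hence $\dim X\le n-3$.

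For $(N,\beta)\in X$ and $\eta=\beta/\alpha$, let $L((N,\beta),t)$ be the union of all faces $A\times B$ of $\Delta\times\Delta$ such that the $N$-diameters of $A$, $B$, and $A\cup B$ are at most $\eta^t$, $\eta^{1-t}$, and~$1$ respectively. These faces need not be $\alpha$-cells. If two of them meet, then the face that they span satisfies the same inequalities. So the maximal ones are disjoint. Condition~(1) of Lemma~\ref{lem_top} is clear, and condition~(2) follows from~\eqref{eq_weights}. We obtain chains $C_0$, $C_1$, $D$, which satisfy in~$J$ the equations
$$
\partial C_i=Y+M_i'+M_i'',\qquad\partial D=C_1-C_0+M'+M''.
$$
Here the chains with one prime lie in the first copy of~$\Delta$, and those with two primes lie in the second. From $\partial\partial D=0$ we get $\partial M'=M_0'-M_1'$. Put
$$
\widehat Y=\partial(C_0-M')=Y+M_1'+M_0''.
$$
Every simplex of $M_1'$ or $M_0''$ has $N$-diameter at most~$\eta$ for some $(N,\beta)\in X$. By~\eqref{eq_mono} and~\eqref{eq_X}, it has $\lambda_1\lambda_4\le\eta^4\alpha^2\beta^{-2}=\eta^2<1$. So it is good by~\eqref{eq_14}.

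3. \textit{The volume.} Let $(N,\beta)\in X$. If $N(v_1)\cdots N(v_n)\le\eta^{n/2}$, then \eqref{eq_Had} and~\eqref{eq_X} give
\begin{equation}\label{eq_det}
|\det(v_1,\ldots,v_n)|^2\le\alpha^6\beta^{6-2n}\eta^n=(\alpha\beta)^{6-n}\le1.
\end{equation}
An $n$-simplex $A*B$ has an odd number of vertices. Hence we can write $\vol=\Omega'+\Omega''$, where the cochain $\Omega'$ is supported on the simplices with $\#A>\#B$, and $\Omega''$ on those with $\#A<\#B$. We have $\Omega''(M')=\Omega'(M'')=0$ and $C_0-M'=C_1+M''-\partial D$. Therefore,
\begin{equation}\label{eq_three}
V_{\widehat Y}=\vol(C_0-M')=\Omega''(C_0)+\Omega'(C_1)-\Omega'(\partial D).
\end{equation}

If a simplex $A*B$ of~$C_0$ has $\#A<\#B$, then at least $n/2$ of the edges at a vertex of~$B$ lie in~$B$. They have norms at most~$\eta$, and the other edges have norms at most~$1$. So $\Omega''(C_0)=O(1)$ by~\eqref{eq_det}. In the same way, $\Omega'(C_1)=O(1)$.

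Now let $A*B$ be a simplex of~$D$, so that $\#A+\#B=n+2$. If $\#A\ne\#B$, then these numbers differ by at least~$2$. On the boundary of $A*B$ the cochain $\Omega'$ then coincides either with~$\vol$ or with zero, and $\Omega'(\partial(A*B))=0$. If $A=\{a_0,\ldots,a_q\}$ and $B=\{b_0,\ldots,b_q\}$, where $q=n/2$, then only the faces omitting a vertex of~$B$ contribute. The alternating sum of their volumes is
$$
\pm\frac1{n!}\det(p_{a_1}-p_{a_0},\ldots,p_{a_q}-p_{a_0},\,p_{b_1}-p_{b_0},\ldots,p_{b_q}-p_{b_0}).
$$
The product of the norms of the columns is at most $\eta^{tq}\eta^{(1-t)q}=\eta^{n/2}$, so \eqref{eq_det} applies again. Thus, all three terms in~\eqref{eq_three} are~$O(1)$.
\end{proof}

The next lemma will produce the cycles to which Proposition~\ref{propos_two} is applied.

\begin{lem}\label{lem_cap}
Every $(n-3)$-cycle of $\Delta\times\Delta$ consisting of thin $\alpha$-cells bounds a chain consisting of thin $\alpha$-cells.
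\end{lem}

\begin{proof}
For $z$ in the support of the cycle, define $N_z$ as in the previous proof, but with $\eta$ replaced by~$1$ in~\eqref{eq_weights}. Since the cells are thin, Lemma~\ref{lem_gen} gives $\lambda_1(N_z)=\alpha^2$ and $\lambda_2(N_z)\le\alpha^{-2}$. Put $f(z)=N_z^{[\alpha^{-2}]}$. The norms in the image~$X$ of~$f$ satisfy $\lambda_1=\alpha^2$ and $\lambda_2=\cdots=\lambda_n=\alpha^{-2}$. This prescribes the values of at least four blocks, so $\dim X\le n-4$.

For $N\in X$, let $L(N)$ be the union of the $\alpha$-cells $A\times B$ such that $A\cup B$ has $N$-diameter at most~$1$. By~\eqref{eq_mono}, any simplex of $N$-diameter at most~$1$ has $\lambda_1\le\alpha^2$ and $\lambda_2\le\alpha^{-2}$, and so it is admissible by Lemma~\ref{lem_minors}. In particular, the cells of $L(N)$ are thin. If two of them, $A\times B$ and $A'\times B'$, meet, then $A\cup A'\cup B\cup B'$ has $N$-diameter at most~$1$. Hence it is admissible, and its clusters are $A\cup A'$ and $B\cup B'$. So the maximal cells of $L(N)$ are disjoint. The core of~$z$ lies in $L(f(z))$, and Lemma~\ref{lem_top} completes the proof.
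\end{proof}

\section{Proofs of Theorems~\ref{theorem_R}, \ref{theorem_Lambda}, and~\ref{theorem_two}}\label{section_final}

The ``only if'' parts of Theorems~\ref{theorem_R} and~\ref{theorem_Lambda} are seen already on the boundary of an $n$-simplex. Its volume is not integral over~$R_2$ for odd $n\ge5$, and is not integral over~$\Lambda_2$ for $n=4,5$, by~\cite[Theorems~1.5 and~1.7]{Gai13}. For $n=3$ it is not even algebraic over the areas of the faces.

To prove integrality over one of our rings, we apply Lemma~\ref{lem_val} to the field of rational functions in the coordinates of the vertices. So we take a valuation that is at most~$1$ on the ring, and we have to show that $|V_Z|\le1$.

\begin{proof}[Proof of Theorem~\ref{theorem_two}]
By Lemma~\ref{lem_minors}, every facet satisfies $\lambda_1\cdots\lambda_{k-1}\lambda_k^2\le1$, and hence $\lambda_k\le1$. Since $k\le n-2$, the left-hand side of~\eqref{eq_good} is at most $\lambda_1\cdots\lambda_{k-1}\lambda_k^{n-k+1}\le1$. So all facets are good, and Theorem~\ref{theorem_good} applies.
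\end{proof}

From now on, $n\ge6$. An admissible facet is good if $\alpha(\sigma)\le1$. By Lemma~\ref{lem_many}(3) and~\eqref{eq_14}, it is also good if $\alpha(\sigma)>1$ and it has at least three clusters. Only facets with $\alpha(\sigma)>1$ and two clusters remain to be considered.

\begin{proof}[Proof of Theorem~\ref{theorem_Lambda}]
If the valuation is at most~$1$ on~$\Lambda_2$, then $|S_\tau|=1$ for all $2$-faces. A facet with two clusters would have three vertices in one of them, which contradicts Lemma~\ref{lem_many}(1). So all facets are good, and $|V_Z|\le1$ by Theorem~\ref{theorem_good}.

Now prescribe arbitrary areas, and suppose that the real polyhedra with these areas have infinitely many volumes. Then $V_Z$ is non-constant on an irreducible component of the complex Zariski closure of the set of these polyhedra. By Lemma~\ref{lem_val}, the function field of this component has a valuation that is trivial on~$\C$ and satisfies $|V_Z|>1$. The squared areas are constants, so all facets are admissible. Let $\sigma$ be a facet with two clusters. By Lemma~\ref{lem_many}(1), the prescribed area of every triangle inside a cluster is zero. So in each of our real polyhedra the vertices of~$\sigma$ lie on two lines, and span an affine subspace of dimension at most~$3$. The latter condition is Zariski closed. Hence $\lambda_4(\sigma)=0$, and $\sigma$ is good. Thus all facets are good, which contradicts Theorem~\ref{theorem_good}.
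\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem_R}]
Let $n$ be even, and let the valuation be at most~$1$ on~$R_2$, so that all facets are admissible. For $\alpha>1$, let $Z_\alpha$ be the part of the chain~$Z$ formed by the facets with two clusters and $\alpha(\sigma)=\alpha$. Only finitely many of these chains are non-zero, and $Z-\sum_\alpha Z_\alpha$ consists of good simplices. Lift every facet $A\sqcup B$ of~$Z_\alpha$, with its orientation and coefficient, to both simplices $A*B$ and $B*A$ of~$J$. We get an $(n-2)$-chain $Y_\alpha$ of $\Delta\times\Delta$ that consists of $\alpha$-cells and satisfies $\pi(Y_\alpha)=2Z_\alpha$.

We claim that the boundary of $Y_\alpha$ in $\Delta\times\Delta$ consists of thin cells. Consider an $\alpha$-cell $A\times B$ of dimension $n-3$ that is not thin, and a facet $\sigma=A\cup B\cup\{v\}$ of~$Z$. If $\alpha(\sigma)>\alpha$, then the clusters of~$\sigma$ are $A\cup B$ and~$\{v\}$. If $\alpha(\sigma)=\alpha$ and $v$ belongs neither to the cluster of~$A$ nor to that of~$B$, then $\sigma$ has exactly three clusters. In both cases Lemma~\ref{lem_many}(2) gives $\lambda_2(\sigma)\le\alpha^{-2}$, so $A\times B$ would be thin. Therefore every such facet belongs to~$Z_\alpha$, and exactly one of its two lifts contains $A*B$. The coefficient of $A*B$ in $\partial Y_\alpha$ thus equals the coefficient of $A\cup B$ in $\partial Z$, which is zero. This proves the claim.

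By Lemma~\ref{lem_cap}, we can complete $Y_\alpha$ to a cycle of $\Delta\times\Delta$ by adding thin $\alpha$-cells. The corresponding simplices are good by~\eqref{eq_14}. Proposition~\ref{propos_two} now gives a cycle $\widehat Y_\alpha$ of~$J$ that differs from $Y_\alpha$ by good simplices and has volume~$O(1)$. The cycle
$$
Z'=2Z-\sum_\alpha\pi(\widehat Y_\alpha)
$$
consists of good simplices, so $V_{Z'}=O(1)$ by Theorem~\ref{theorem_good}. Hence $2V_Z=V_{Z'}+\sum_\alpha V_{\widehat Y_\alpha}=O(1)$, that is, $|V_Z|\le1$.
\end{proof}

\end{document}
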